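\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{fact}{Fact}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\def\O{\mathcal O}
\def\C{\mathbb C}
\def\E{\mathsf E}
\def\F{\mathsf F}
\def\R{\mathbf R}
\def\RHom{\mathbf R\mathrm{Hom}}
\def\Hom{\mathrm{Hom}}
\def\Ext{\mathrm{Ext}}
\def\tr{\mathrm{tr}\,}
\def\ep{\varepsilon}

\begin{document}

\title{Strange duality with marked points on $K3$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Strange duality concerns two moduli spaces whose sheaves satisfy $\chi(A\otimes F)=0$. We prove a duality on $K3$ surfaces for pairs with $\chi(A\otimes F)=k>0$, in an explicit numerical range. The defect $k$ is absorbed by Young diagrams placed at points of the surface, and the duality transposes the diagrams. It holds in all cohomological degrees and for all positions of the points. We deduce a vanishing theorem and a Verlinde formula with marked points.
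\end{abstract}
\maketitle

\section{Introduction}

Let $(X,H)$ be a polarized complex $K3$ surface. We record sheaves and complexes by their Mukai vectors $v(E)=\mathrm{ch}(E)\sqrt{\mathrm{td}\,X}$, and set
$$\chi(v,w)=-\langle v,w\rangle,\qquad \chi(v\otimes w)=-\langle v^\vee,w\rangle,\qquad d_v=\tfrac12\langle v,v\rangle.$$
The degree is the positive multiple of intersection with $H$ which maps $\mathrm{NS}(X)$ onto $\mathbb Z$.

When $\chi(v\otimes w)=0$, the moduli spaces $M_v$ and $M_w$ carry Theta line bundles $\Theta_w$ and $\Theta_v$ with equal Euler characteristics. Following Le Potier, one expects their spaces of sections to be dual. This was proposed for $K3$ surfaces by O'Grady \cite{OG}, and for abelian and $K3$ surfaces by Marian and Oprea \cite{MO1}. On a curve, the corresponding statement is the case without marked points of rank-level duality. There the Euler characteristic need not vanish, and Young diagrams at marked points make up the difference \cite{NT}, \cite{Ou}. The purpose of this paper is to establish this larger duality on $K3$ surfaces.

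Let $v,w$ have ranks $r,r'>0$ and degrees $e,e'$, and put $k=\chi(v\otimes w)$.

\begin{assumption}\label{A1}\leavevmode
\begin{itemize}
\item[(i)] The integer $m=re'+r'e$ is positive, and divides $r+r'$ and $e'-e$;
\item[(ii)] $k\geq0$ and $d_v,d_w\geq\max(k,1)$;
\item[(iii)] $d_v+d_w-k>m^2$.
\end{itemize}
\end{assumption}

The basic example is $\mathrm{Pic}\,X=\mathbb ZH$, with
$$v=(r,H,a),\quad w=(r',H,b),\qquad a,b\leq0,\quad a+b<-(r+r'),\quad 0\le k\leq H^2/2.$$
Here the ranks are arbitrary. In general, (i) forces rank and degree to be coprime. Thus the moduli spaces $M_v$, $M_w$ of slope stable sheaves are smooth and projective, of dimensions $2d_v+2$ and $2d_w+2$.

Let $A$ and $F$ be the universal sheaves, possibly twisted, and let $A_x$, $F_x$ be their derived restrictions to a point $x\in X$. Fix $A_0\in M_v$ and $F_0\in M_w$, and put
$$\Theta_w=\det\R\Gamma(X,A\otimes F_0)^{-1},\qquad \Theta_v=\det\R\Gamma(X,A_0\otimes F)^{-1}.$$
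Rescaling $A$ acts on $\Theta_w$ with weight $-k$. Hence $\Theta_w\otimes A^{\boxtimes k}$ is a well-defined untwisted complex on $M_v\times X^k$, and likewise for $F$. Pushing forward to $X^k$, we obtain the {\it Verlinde complexes}
$$\mathbf V=\R\mathrm{pr}_\star(\Theta_w\otimes A^{\boxtimes k}),\qquad \mathbf W=\R\mathrm{pr}_\star(\Theta_v\otimes F^{\boxtimes k}).$$
If $A\otimes F$ has exactly $k$ sections, their wedge product can be evaluated at $k$ points. This gives a morphism $\mathsf{SD}:\mathbf W^\vee\to\mathbf V$, defined in Subsection \ref{morphism}.

\begin{theorem}\label{T1}
Under Assumption \ref{A1}, $\mathsf{SD}:\mathbf W^\vee\to\mathbf V$ is an isomorphism in $\mathbf D^b(X^k)$. It is equivariant for the symmetric group $\mathfrak S_k$, up to the sign character.
\end{theorem}

Taking fibers of this isomorphism gives the following. We write $\mathbb S_\lambda$ for the Schur functor of a Young diagram $\lambda$, and $\lambda^T$ for the transposed diagram.

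\begin{theorem}\label{T2}
Under Assumption \ref{A1}, let $x_1,\ldots,x_\ell$ be any distinct points of $X$. Let $\lambda_1,\ldots,\lambda_\ell$ be Young diagrams with at most $r$ rows and $r'$ columns each, and with $k$ boxes in total. Then
$$H^0\Big(M_w,\ \Theta_v\otimes\bigotimes_i\mathbb S_{\lambda_i^T}F_{x_i}\Big)^\vee\ \cong\ H^0\Big(M_v,\ \Theta_w\otimes\bigotimes_i\mathbb S_{\lambda_i}A_{x_i}\Big),$$
and both sheaves have no higher cohomology. In particular, these spaces form dual vector bundles over the configuration space of $X$.
\end{theorem}

\begin{theorem}\label{T3}
Under Assumption \ref{A1}, for any distinct points $x_1,\ldots,x_k$,
$$h^0(M_v,\Theta_w\otimes A_{x_1}\otimes\cdots\otimes A_{x_k})=[z^{d_v+1}]\ (1+z)^{d_v+d_w+2-k}\,(r+r'z)^k.$$
\end{theorem}

For $k=0$, the right hand side is the binomial coefficient of \cite{GNY} and \cite{OG}.

We derive these results from a statement about complexes. Let $\sigma$ be a stability condition in Bridgeland's component \cite{Br}, whose central charge $Z$ has discrete image. Let $v,w$ now be primitive Mukai vectors for which $\sigma$ is generic. Let $M_v$, $M_w$ parametrize the stable objects $E$, $F$ of these classes, with phases $\phi_v$, $\phi_w$. They are projective irreducible symplectic manifolds \cite{BM1}. The object $E$ plays the role of $A^\vee$, so we put $k=\chi(v,w)$ and $u=v+w$.

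\begin{assumption}\label{A2}\leavevmode
\begin{itemize}
\item[(i)] $\phi_v<\phi_w<\phi_v+1$;
\item[(ii)] $k\ge0$ and $d_v,d_w\geq\max(k,1)$;
\item[(iii)] $\langle y,u-y\rangle>0$ for every integral algebraic Mukai vector $y$ such that $Z(y)$ lies in the open parallelogram $\Pi$ spanned by $Z(v)$ and $Z(w)$;
\item[(iv)] if $k>0$, then $v$, $w$ and the class of a point are linearly independent. Moreover, for each $x\in X$, the complexes $E_x^\vee$ on $M_v$ and $F_x$ on $M_w$ lie in degrees $\leq0$, and generically in degree $0$.
\end{itemize}
\end{assumption}

\begin{theorem}\label{T4}
Under Assumption \ref{A2}, the conclusion of Theorem \ref{T1} holds with $E^\vee$ in place of $A$.
\end{theorem}

\begin{remark}
Suppose $k=0$ and $\ker Z$ is orthogonal to $v$ and $w$. Write $y=av+bw+n$, with $n$ in the negative definite space $\ker Z$. Then
$$\langle y,u-y\rangle=2a(1-a)d_v+2b(1-b)d_w-\langle n,n\rangle,$$
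so (iii) is automatic. For $k>0$ it is a restriction. We do not know the optimal range for $k$, and we do not treat abelian surfaces.
\end{remark}

The closest earlier results concern $k=0$. Marian, Oprea and Yoshioka \cite{MOY} proved the duality for generic $K3$ surfaces, with $c_1=H$ and under inequalities similar to ours, by Fourier-Mukai transforms on elliptic surfaces. Related results for abelian and elliptic surfaces are in \cite{BMOY} and \cite{Ma}. We know of no previous higher rank duality with marked points on a surface.

Our argument starts from the idea used on curves by Belkale \cite{B} and by Marian and Oprea \cite{MO2}, and carried to del Pezzo surfaces in \cite{BGJ}. If $E\to G\to F$ and $E'\to G\to F'$ are two points of a Quot scheme, then the composite $E\to F'$ vanishes only when the points agree. Those papers count the points of a finite Quot scheme and compare with a known dimension. We instead turn the observation into a residue formula, in the spirit of the Bezoutians of \cite{SS}, which expresses every cohomology class through $\mathsf{SD}$. The unstable kernels which occur are handled by the weight method of Teleman \cite{Te} and Halpern-Leistner \cite{HL2}.

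Assumption \ref{A2} is in force in Sections \ref{S2}--\ref{S6}. Functors and zero loci are derived unless stated otherwise.

\section{Preliminaries on the duality morphism}\label{S2}

\subsection{The morphism}\label{morphism}
For two families of complexes, $\RHom(E,F)$ denotes the relative Hom complex on the base, and $\Theta(E,F)=\det\RHom(E,F)^{-1}$. We write $\mathcal M_v\to M_v$ for the $\mathbb G_m$-gerbe of stable objects. Complexes of weight zero on $\mathcal M_v$ are regarded as complexes on $M_v$. Fix $E_0\in M_v$, $F_0\in M_w$ and points $x_1,\ldots,x_k$, not necessarily distinct. Set
$$\E=\Theta(E,F_0)\otimes\bigotimes_iE_{x_i}^\vee\ \text{ on }M_v,\qquad \F=\Theta(E_0,F)\otimes\bigotimes_iF_{x_i}\ \text{ on }M_w.$$
Their hypercohomologies are the derived fibers of $\mathbf V$ and $\mathbf W$.

Let $W=[W_0\xrightarrow{d}W_1]$ be a complex of vector bundles of ranks $p+k$ and $p$, in degrees $0$ and $1$. The maximal minors of $d$ form a section of $\det W^{-1}\otimes\Lambda^kW_0$. Its contraction with $d$ vanishes, so it defines an antisymmetric class
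$$\mathsf a\in H^0(\det W^{-1}\otimes W^{\otimes k}).$$
By stability and Serre duality, $W=\RHom(E,F)$ has this form on $\mathcal M_v\times\mathcal M_w$. There $\mathsf a$ is independent of the resolution, being the tautological section where $d$ is surjective and zero elsewhere. By the see-saw theorem, $\Theta(E,F)\cong\Theta(E,F_0)\boxtimes\Theta(E_0,F)$. The evaluations $W\to E^\vee_{x_i}\otimes F_{x_i}$ therefore carry $\mathsf a$ to a class
\begin{equation}\label{theta}
\theta=\sum_l s_l\otimes t_l\in H^0(M_v\times M_w,\E\boxtimes\F),
\end{equation}
where $(t_l)$ is a homogeneous basis of $H^\star(\F)$ and $s_l\in H^\star(\E)$. Letting the points vary, we obtain $\mathsf{SD}$ and its equivariance. The main task is to show that the classes $s_l$ span $H^\star(\E)$.

\subsection{Traces}
Let $S=\mathrm{Spec}\,\C[\ep]$, with $\ep$ in cohomological degree $-1$. Extensions of a perfect complex $P$ from a classical stack $Y$ to $Y\times S$ are classified by $\tau\in\Ext^2(P,P)$. The extension $P_\tau$ lies in a triangle
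\begin{equation}\label{triangle}
P[1]\xrightarrow{\ \ep\ }P_\tau\to P\xrightarrow{\ \tau\ }P[2],
\end{equation}
and $\det P_\tau$ is classified by $\tr\tau$. On any derived stack $T$, classes $\varphi\in H^{-1}(\O_T)$ and $\kappa\in H^2(\O_T)$ have a product in $H^1(\tau^{<0}\O_T)$. Its exponential is a line bundle $\exp(\varphi\kappa)$, trivial on the classical truncation. On $Y\times S$, we have $\exp(\ep\kappa)=\O_\kappa$.

Fix a generator $\eta$ of $H^2(\O_X)$. We attach two classes to a family $P$ of complexes on $X$ over $T$:
$$\ep(P)\in H^{-1}(\O_T),\qquad\kappa(P)\in H^2(\O_T).$$
Each component of the derived Picard stack of $X$ is $B\mathbb G_m\times S$, see \cite{STV}. So $\det P$ is an external product twisted by $\exp(\ep(P)\eta)$, and this defines $\ep(P)$. The class $\kappa(P)$ is the trace of $\eta$ acting on $\R\Gamma(X,P)$. Both are additive in triangles. We write $\kappa_v$, $\kappa_w$ for the classes of the universal families.

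\begin{lemma}\label{trace}
We have $H^\star(M_w,\O)=\C[\kappa_w]/(\kappa_w^{d_w+2})$. If $P$ is a complex on $X$ and $\tau\in\Ext^2(P,P)$ has trace $\eta$, then $\tau$ acts on $\RHom(P,F)$ and on $\RHom(F,P)$ with trace $\pm\kappa_w$. The same holds for $M_v$.
\end{lemma}

\begin{proof}
We may pass to a Brauer-Severi variety over $M_w$ carrying an untwisted family, as this does not change $H^\star(\O)$. Traces take values in Hochschild homology and commute with Fourier-Mukai functors, and $HH_{-2}(X)=H^2(\O_X)$. The action of such a functor on Hochschild homology agrees with its cohomological transform \cite{MS}. So each trace in question, as well as $\kappa_w$, equals $\pm\int_X\eta\cdot\mathrm{ch}_2(F)$. Up to sign, this is the image of $\eta$ under the Mukai isomorphism $w^\perp\cong H^2(M_w)$ of \cite{BM1}. It is thus the conjugate of a symplectic form.
\end{proof}

\subsection{Two infinitesimal autoequivalences}
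A class $\xi\in HH^2(X)=\Ext^2(\O_\Delta,\O_\Delta)$ extends the kernel $\O_\Delta$ over $S$. We obtain an $S$-linear autoequivalence which takes $P$ to $P_{\xi_P}$, where $\xi_P\in\Ext^2(P,P)$ is the obstruction class of \cite{To}. The trace of $\xi_P$ is the contraction of $\xi$ with $v(P)$. The contraction pairing $HH^2(X)\times HH_0(X)\to H^2(\O_X)=\C\eta$ is perfect. By Assumption \ref{A2}(iv), we may choose $\xi$ and $\xi'$ with
$$\xi(v)=0,\qquad\xi(w)=1,\qquad\xi'(v)=1,$$
both vanishing on the class of a point if $k>0$. Call the autoequivalences $\Psi$ and $\Psi'$. The trace is injective on $\Ext^2$ of a simple object, so both fix each $\O_{x_i}$ up to isomorphism.

Let $\mathfrak M_v$, $\mathfrak M_w$ be the derived stacks of stable objects.

\begin{lemma}\label{action}\leavevmode
\begin{itemize}
\item[(i)] The families $\Psi'E$ and $\Psi F$ give equivalences $\mathcal M_v\times S\cong\mathfrak M_v$ and $\mathcal M_w\times S\cong\mathfrak M_w$. The projections to $S$ are given by the classes $\ep(E)$ and $\ep(F)$.
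\item[(ii)] There is a retraction $\mu:\mathcal M_v\times S\to\mathcal M_v$ with $\mu^\star E\cong\Psi E$, and $\mu^\star\E\cong\E\otimes\exp(\pm\ep\kappa_v)$.
\item[(iii)] For each $c\in\C$, there is an exact sequence
$$0\to H^{j+1}(\E)\xrightarrow{\ \ep\ }H^j\big(M_v\times S,\E\otimes\exp(c\ep\kappa_v)\big)\to H^j(\E)\to0.$$
\end{itemize}
\end{lemma}

\begin{proof}
The first map in (i) is the identity on truncations. On tangent complexes it takes $T_S=\C[-1]$ isomorphically to $\Ext^2(E,E)[-1]$, since $\xi'_E\neq0$. Hence it is an equivalence, and $\ep(\Psi'E)=\xi'(v)\ep=\ep$. The second map is treated in the same way.

Since $\ep(\Psi E)=\xi(v)\ep=0$, the classifying map of $\Psi E$ factors through $\mathcal M_v\subset\mathfrak M_v$. This gives $\mu$. Furthermore,
$$(\Psi E)^\vee_{x_i}=\RHom(E,\Psi^{-1}\O_{x_i})\cong E^\vee_{x_i},\qquad\Theta(\Psi E,F_0)=\Theta(E,\Psi^{-1}F_0).$$
By Lemma \ref{trace} and $\xi(w)=1$, the last line bundle is $\Theta(E,F_0)\otimes\exp(\pm\ep\kappa_v)$. This proves (ii).

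Every $s\in H^\star(\E)$ now has the lift $\mu^\star s$. By \eqref{triangle}, $\kappa_vs=0$. Applying \eqref{triangle} with $\tau=c\kappa_v$ gives (iii).
\end{proof}

\section{Extension to unstable objects}\label{S3}

Let $\mathcal A$ be the heart of objects with phases in $(\phi_w-1,\phi_w]$. Write
$$Z(y)=a(y)Z(v)+b(y)Z(w).$$
Then $a\geq0$ on $\mathcal A$, and a nonzero object has $a=0$ exactly when it is semistable of phase $\phi_w$. In particular, each $F\in M_w$ is a simple object of $\mathcal A$. We use the following results, from \cite[Section 6]{HL1} and \cite[Section 7]{AHH} for (i), and from \cite[Section 5]{HL2} and \cite{HL3} for (ii).

\begin{fact}\label{strata}\leavevmode
\begin{itemize}
\item[(i)] The Harder-Narasimhan filtrations define a $\Theta$-stratification of the stack of objects of $\mathcal A$. The polygons grow under specialization. The stratum of type $(y_1,\ldots,y_q)$ is the derived stack of filtered objects with semistable factors $E_i$ of classes $y_i$, and has finite type.
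\item[(ii)] Let $\mathfrak S$ be a closed $\Theta$-stratum of a quasi-smooth stack, with normal complex $N$. The cohomology of a perfect complex $P$ with supports in $\mathfrak S$ has an exhaustive filtration, with graded pieces
$$\R\Gamma(\mathfrak S,\ P\otimes\mathrm{Sym}^jN\otimes\det N)[-\mathrm{rank}\,N],\qquad j\geq0.$$
\end{itemize}
\end{fact}

Let $\mathfrak U$ be the derived stack of objects of $\mathcal A$ of class $v$ whose Harder-Narasimhan polygon has all its intermediate vertices in $\Pi$. It is open in the stack of all objects, and quasi-smooth by Serre duality. It contains $\mathfrak M_v$, and has finitely many strata by the support property. For $\alpha\in\C$, consider on $\mathfrak U\times M_w$ the complex
$$\widetilde\E=\Theta(E,F)\otimes\Theta(E_0,F)^{-1}\otimes\bigotimes_iE^\vee_{x_i}\otimes\exp\big(\alpha\,\ep(E)\,(\kappa(E)+\kappa(F))\big).$$
Its restriction to $\mathcal M_v\times M_w$ is the pullback of $\E$.

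\begin{proposition}\label{extend}
There is $\alpha\neq0$ such that every $s\in H^j(M_v,\E)$ extends to a class $\widetilde s\in H^j(\mathfrak U\times M_w,\widetilde\E)$.
\end{proposition}

\begin{proof}
We first extend to $\mathfrak M_v\times M_w=\mathcal M_v\times S\times M_w$. The line bundle
$$\Theta(\Psi'E,F)\otimes\Theta(E_0,F)^{-1}\otimes\Theta(E,F_0)^{-1}$$
is trivial on the truncation, so it equals $\exp(c_1\ep\kappa_v+c_2\ep\kappa_w)$ for some constants. Setting $E=E_0$ and using Lemma \ref{trace}, we find $c_2=\pm1$. Take $\alpha=-c_2$. Since $\Psi'$ fixes the $\O_{x_i}$, the complex $\widetilde\E$ is then pulled back from $\E\otimes\exp((c_1+\alpha)\ep\kappa_v)$. The class $s$ lifts by Lemma \ref{action}(iii).

It remains to show that $\widetilde\E$ has no cohomology with supports in $\mathfrak S\times M_w$, for each unstable stratum $\mathfrak S$. Let the type be $(y_1,\ldots,y_q)$, by decreasing phase, and put $z_l=y_1+\cdots+y_l$. Let $\mathbb G_m$ act on the factor $E_i$ with weight $q-i$. At a split object,
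$$N=\bigoplus_{i<i'}\RHom(E_i,E_{i'})[1].$$
Thus $N$ has negative weights, and $\det N$ has weight $-\sum_{l<q}\langle z_l,v-z_l\rangle$. The line bundle $\Theta(E,F)$ has weight $-\sum_{l<q}\langle z_l,w\rangle$. The complexes $E_{x_i}^\vee$ have nonpositive weights, and the remaining factors of $\widetilde\E$ have weight zero. So all weights of $\widetilde\E\otimes\mathrm{Sym}^jN\otimes\det N$ are at most
$$-\sum_{l<q}\langle z_l,u-z_l\rangle,$$
which is negative by Assumption \ref{A2}(iii).

The map from $\mathfrak S$ to the stack of graded objects has relative tangent complex built from the $\RHom(E_{i'},E_i)[1]$ with $i<i'$. Functions along its fibers therefore have nonpositive weights. After pushing forward, only negative weights of a central $\mathbb G_m$ remain, and the cohomology vanishes. We conclude by Fact \ref{strata}(ii), adding the strata one at a time.
\end{proof}

\section{A family of extensions}\label{S4}

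\begin{lemma}\label{BN}
For each $E\in M_v$, there is $F\in M_w$ with $\Ext^1(E,F)\neq0$.
\end{lemma}

\begin{proof}
Otherwise $W=\RHom(E,F)$ is a vector bundle of rank $k$ on $\mathcal M_w$. Let $\tau\in\Ext^2(W,W)$ be induced by the element of $\Ext^2(E,E)$ of trace $\eta$. Then $\tau^2=0$, and $\tr\tau=\pm\kappa_w$. By Newton's identities, the trace of $\tau^{\otimes(k+1)}$ on $\Lambda^{k+1}W$ is $(\pm\kappa_w)^{k+1}/(k+1)!$. This is nonzero because $k\leq d_w$, whereas $\Lambda^{k+1}W=0$.
\end{proof}

The locus $\{\Ext^1(E,F)\neq0\}$ in $M_v\times M_w$ is determinantal, so its components have codimension at most $k+1$. By the Lemma, some component $\Sigma$ dominates $M_v$. The nonzero classes in $\Ext^1(F,E)=\Ext^1(E,F)^\vee$, up to scalars, form a projective scheme over $\Sigma$. Pull it back to Brauer-Severi varieties, and resolve a component which dominates $\Sigma$. We obtain a smooth connected projective variety $B\to\Sigma$, carrying a family of nowhere split extensions
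$$E_B\to G\to F_B.$$
Let $\pi:B\to M_v$ be the projection, and let $\kappa_1=\kappa(E_B)$ and $\kappa_2=\kappa(F_B)$.

\begin{proposition}\label{retract}
There is a morphism $\rho:\R\pi_\star\exp(\alpha\ep\kappa_2)\to\O$ on $M_v\times S$ with $\rho(\ep)=\ep$.
\end{proposition}

\begin{proof}
Let $n=d_v+1$. We claim that
\begin{equation}\label{notin}
\kappa_1^n\notin\kappa_2\cdot H^{2n-2}(B,\O).
\end{equation}
The conjugates $\bar\kappa_1$, $\bar\kappa_2$ are the pullbacks of the symplectic forms. At a general point $(E,F)$ of $\Sigma$, the tangent space $T\Sigma$ surjects onto $T_EM_v$. The kernel is a subspace of $T_FM_w$ of codimension at most $k+1\leq\frac12\dim M_w$. Together with a suitable Lagrangian subspace $\Lambda$, it spans $T_FM_w$. Then $T\Sigma\cap(T_EM_v\oplus\Lambda)$ still surjects onto $T_EM_v$. So a general tangent space of $B$ has a subspace which maps isomorphically to $T_EM_v$, and into $\Lambda$. On this subspace $\bar\kappa_2=0$ and $\bar\kappa_1^n\neq0$. This proves \eqref{notin}.

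Choose a functional on $H^{2n}(B,\O)$ which kills the multiples of $\kappa_2$ but not $\kappa_1^n$. By Serre duality on $M_v$, it is a morphism $\rho_0:\R\pi_\star\O_B\to\O_{M_v}$ with $\rho_0\circ\kappa_2=0$. After scaling, $\rho_0(1)=1$. By \eqref{triangle}, $\rho_0[1]$ extends to an $\O_{M_v}$-linear map $\R\pi_\star\exp(\alpha\ep\kappa_2)\to\O_{M_v}[1]$. Since $\omega_S=\O_S[-1]$, duality for $M_v\times S\to M_v$ turns this map into $\rho$.
\end{proof}

\section{A residue formula}\label{S5}

Let $Q\to B$ be a proper quasi-smooth morphism of virtual dimension $k$ to a smooth variety, with dualizing complex $K[k]$. Let $W=[W_0\to W_1]$ be a complex of rank $k$ on $Q$, and let $c:\O\to W$ be a morphism. Suppose that the derived zero locus of $c$ is a section $i:B\to Q$. There are Gysin maps
$$i_\star:H^j(B,i^\star P)\to H^{j+k}(Q,K\otimes P).$$
Define $J$ by the triangle $J\to\O\xrightarrow{c}W\to J[1]$. Then $i^\star J=\O\oplus i^\star W[-1]$, and we denote by $\mathbf 1$ the resulting section of $i^\star J^{\otimes k}$. Put $\mathcal K=\det W^{-1}\otimes J[1]^{\otimes k}$, and let $\bar{\mathsf a}\in H^0(\mathcal K)$ be the image of the class $\mathsf a$ of Subsection \ref{morphism}.

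\begin{proposition}\label{residue}
There is an isomorphism $i^\star\det W^{-1}\cong i^\star K$ such that, for every perfect $P$ and every morphism $\psi:\det W^{-1}\otimes J^{\otimes k}\to K\otimes P$,
$$\psi(\bar{\mathsf a})=i_\star\big((i^\star\psi)(\mathbf 1)\big).$$
\end{proposition}

\begin{proof}
We have $i^!\mathcal K=i^\star(K^{-1}\otimes\det W^{-1}\otimes J^{\otimes k})$. This complex lies in degrees $\geq0$, and its zeroth cohomology is a line bundle. It suffices to factor $\bar{\mathsf a}$ as $\O\to i_\star\O_B\xrightarrow{\gamma}\mathcal K$, with $\gamma$ adjoint to a generator of this line bundle. The formula then follows from the naturality of the adjunction.

We work on the universal example
$$\mathcal Y=\big[\{(d,c)\in\Hom(\C^{p+k},\C^p)\times\C^{p+k}:dc=0\}\big/GL_{p+k}\times GL_p\big].$$
It is a complete intersection. The zero locus of $c$, as a section of $W$, is the smooth stack $\mathcal Y_0$ of all matrices $d$, of codimension $k$ in $\mathcal Y$. The dualizing complex of $\mathcal Y\to\mathcal Y_0$ is $\det W^{-1}[k]$. Hence $i^!\mathcal K=i^\star J^{\otimes k}$, and $\mathbf 1$ defines a morphism $\gamma_0:i_\star\O\to\mathcal K$. We make three observations.

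First, $\bar{\mathsf a}$ vanishes off $\mathcal Y_0$. There $J[1]=[W_0/c\to W_1]$, and $dc=0$ implies $c\wedge\mathsf a=0$. So $\mathsf a$ maps to zero in $\Lambda^k(W_0/c)$.

Second, $\bar{\mathsf a}\neq0$. Where $d$ is surjective, $W$ is a vector bundle and the antisymmetric summand of $\mathcal K$ is the Koszul resolution of $\O_{\mathcal Y_0}$. In it, $\bar{\mathsf a}$ is the class of $1$.

Third, $H^0_{\mathcal Y_0}(\mathcal Y,\mathcal K)$ is spanned by $\gamma_0(1)$. To see this, resolve $\O_{\mathcal Y}$ by the Koszul complex on the total space of $W_0$ over $\mathcal Y_0$. The local cohomology of $\mathcal K$ is built from the terms
$$\mathrm{Sym}^{l}W_0\otimes\det W_0\otimes\Lambda^{l'}W_1^\vee\otimes\det W^{-1}\otimes J^{\otimes k}\,[l'-p].$$
The common scaling of $W_0$ and $W_1$ acts with weight $l+(p-l')$, plus a nonnegative weight from $J=[\O\to W_0\to W_1]$. The only term of weight zero is $\O_{\mathcal Y_0}$, in degree zero. So the group in question is $H^0(\mathcal Y_0,\O)=\C$. All terms lie in degrees $\geq0$, so $\Hom(i_\star\O,\mathcal K)$ injects into this group. This proves the third observation.

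It follows that $\bar{\mathsf a}$ is a nonzero multiple of $\gamma_0(1)$. The data $(W,c)$ define a morphism $Q\to\mathcal Y$ with $Q\times_{\mathcal Y}\mathcal Y_0=B$. Along $B$, its cotangent complex is that of $B\to\mathcal Y_0$, a morphism of smooth stacks. So it is quasi-smooth near $B$, hence of finite Tor-dimension there, and pullback commutes with $i^!$. The pullback of the above multiple of $\gamma_0$ is the required $\gamma$.
\end{proof}

\section{The duality for stable complexes}\label{S6}

\subsection{The scheme of quotients}
Take $B$ as in Section \ref{S4}, and consider the family $\Psi G$ over $B\times S$. Let
$$f:Q\to B\times S$$
parametrize pairs $(F,g)$, where $F$ is a point of the classical stack $\mathcal M_w$ and $g:\Psi G\to F$ is nowhere zero. Define $E$ on $Q$ by the triangle
$$E\to\Psi G\xrightarrow{\ g\ }F\xrightarrow{\ \partial\ }E[1].$$

\begin{lemma}\label{quot}\leavevmode
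\begin{itemize}
\item[(i)] The morphism $f$ is proper and quasi-smooth, with dualizing complex $\Theta(E,F)[k+1]$.
\item[(ii)] The family $E$ defines a morphism $Q\to\mathfrak U$.
\item[(iii)] Let $c$ be the composite $\Psi E_B\to\Psi G\to F$, viewed as a section of $W=\RHom(\Psi E_B,F)$. Its derived zero locus is the section $i:B\to Q$ given by $G\to F_B$, over the closed point of $S$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a point of $B$, and let $0\neq G'\subsetneq G$ be a subobject in $\mathcal A$. Its image in $F_B$ is $0$ or $F_B$. By stability, $b(G'\cap E_B)\leq0$, with equality only if the intersection is $0$ or $E_B$. Also $a(G'\cap E_B)>0$ unless the intersection is $0$. Since the extension does not split, we conclude that
\begin{equation}\label{sub}
a(G')>0,\qquad b(G')<1.
\end{equation}

In particular $\Hom(F,G)=0$ for $F\in M_w$, so $\RHom(G,F)$ lies in degrees $0$ and $1$. The projectivization $Q$ of $\RHom(\Psi G,F)$ is therefore proper and quasi-smooth over $B\times S\times M_w$. The virtual dimension of $f$ is $\chi(u,w)-1+\dim M_w=k+1$. Both $K_{M_w}$ and $\det\RHom(F,F)$ are trivial. So the determinant of the cotangent complex of $f$ is $\Theta(\Psi G,F)\cong\Theta(E,F)$. This proves (i).

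At a closed point, $g$ is surjective in $\mathcal A$, so $E\subset G$. A proper nonzero step of the Harder-Narasimhan filtration of $E$ has $b>0$. It has $a<1$, since the quotient has phases less than $\phi_w$. With \eqref{sub}, this proves (ii).

A null-homotopy of $c$ is a factorization of $g$ through a nowhere zero map $\Psi F_B\to F$. By stability, such a map is an isomorphism. Hence the zero locus is $(B\times S)\times_{\mathfrak M_w}\mathcal M_w$. By Lemma \ref{action}(i), this is $(B\times S)\times_S\mathrm{Spec}\,\C=B$.
\end{proof}

\subsection{Proof of Theorem \ref{T4}}
Let $s\in H^j(M_v,\E)$. We show that $s$ is a combination of the classes $s_l$ of \eqref{theta}. By Assumption \ref{A2}(iv), we may assume $j\leq2n=\dim M_v$.

On $Q$ we have $\ep(F)=0$, since $F$ comes from a classical stack. By additivity,
$$\ep(E)=\ep(\Psi G)=\xi(u)\ep=\ep,\qquad\ep\cdot(\kappa(E)+\kappa(F))=\ep\cdot\kappa(\Psi G)=\ep(\kappa_1+\kappa_2).$$
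So the exponential factor of $\widetilde\E$ is pulled back from the line bundle $\mathcal N=\exp(\alpha\ep(\kappa_1+\kappa_2))$ on $B\times S$. Proposition \ref{extend} and Lemma \ref{quot}(ii) give a class
$$\widetilde s\in H^j\Big(Q,\ \Theta(E,F)\otimes\Theta(E_0,F)^{-1}\otimes\bigotimes_iE_{x_i}^\vee\otimes f^\star\mathcal N\Big),\qquad i^\star\widetilde s=\pi^\star s.$$
Apply $\partial:F_{x_i}\to E_{x_i}[1]$ to each factor of $t_l$, contract with $\widetilde s$, and take the Grothendieck trace along $f$. We obtain
$$\nu_l=f_\star\langle\widetilde s,\partial^{\otimes k}t_l\rangle\in H^{j+\deg t_l-1}(B\times S,\mathcal N).$$

We now use Proposition \ref{residue} for $Q\to B$, with $K=\Theta(E,F)$ and with $W$, $c$ as in Lemma \ref{quot}(iii). By Lemma \ref{action}(ii), $W$ is pulled back from $\mathcal M_v\times\mathcal M_w$, by $\mu\circ\pi$ on the first factor. The section $c$ lifts to $\RHom(\Psi E_B,\Psi G)$. This gives a morphism $h:J\to\RHom(\Psi E_B,E)$ which carries the connecting map $W\to J[1]$ to $\partial$. Along $B$, it takes the distinguished section of $J$ to the identification $E_B\cong i^\star E$. Evaluating $h$ at the points $x_i$ and contracting with $\widetilde s$, we define
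$$\psi:\det W^{-1}\otimes J^{\otimes k}\to\pi^\star\mu^\star\E\otimes\Theta(E_0,F)\otimes\bigotimes_iE_{x_i}\to K\otimes f^\star(\pi^\star\mu^\star\E\otimes\mathcal N)[j].$$
By construction, $\psi(\bar{\mathsf a})=\sum_l\pm\,\pi^\star\mu^\star s_l\cdot\langle\widetilde s,\partial^{\otimes k}t_l\rangle$. Also $(i^\star\psi)(\mathbf 1)=C\pi^\star s$, where $C$ is a unit on $B$ and hence a nonzero constant. The composite $f_\star i_\star$ is the Gysin map of $B\subset B\times S$, which is multiplication by $\ep$. The Proposition therefore gives
$$C\ep\,\pi^\star s=\sum_l\pm\,\pi^\star\mu^\star s_l\cdot\nu_l\quad\text{in }H^{j-1}(B\times S,\pi^\star\mu^\star\E\otimes\mathcal N).$$
Put $\mathcal L=\exp(\alpha\ep\kappa_v)$, so that $\mathcal N=\pi^\star\mathcal L\otimes\exp(\alpha\ep\kappa_2)$. Apply the morphism $\rho$ of Proposition \ref{retract}. By the projection formula,
\begin{equation}\label{key}
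C\ep\,s=\sum_l\pm\,\mu^\star s_l\cdot\rho(\nu_l)\quad\text{in }H^{j-1}(M_v\times S,\mu^\star\E\otimes\mathcal L),
\end{equation}
where $\rho(\nu_l)\in H^\star(M_v\times S,\mathcal L)$.

Since $\alpha\neq0$, Lemma \ref{trace} and \eqref{triangle} show that $H^\star(\mathcal L)$ has a basis consisting of $\ep$, in degree $-1$, and a class $\varpi$ of degree $2n$. We claim that the multiples of $\varpi$ contribute nothing to \eqref{key}. In such a term, $s_l$ has degree $j-1-2n<0$. By Assumption \ref{A2}(iv), $\E$ is a vector bundle on some nonempty open set $U$. So $s_l$ vanishes on $U$, and $\mu^\star s_l$ vanishes on $U\times S$. On the other hand, the complement of a point of $U$ in $M_v$ has no coherent cohomology in degrees $\geq2n$. Hence $\varpi$ comes from cohomology with supports at that point. By excision, $\mu^\star s_l\cdot\varpi=0$.

Equation \eqref{key} now reads $\ep\,(Cs-\sum_lc_ls_l)=0$ for some constants $c_l$. By Lemma \ref{action}(ii) and (iii), multiplication by $\ep$ is injective. Thus $\theta$ induces a surjection $H^\star(\F)^\vee\to H^\star(\E)$.

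The derived dual preserves Bridgeland's component and reverses phases \cite[Proposition 2.11]{BM2}. Replacing $(E,F)$ by $(F^\vee,E^\vee)$ preserves Assumption \ref{A2}, the complex $\RHom(E,F)$ and the class $\theta$, while it exchanges $\E$ and $\F$. So the transposed map is surjective as well. Therefore $\mathsf{SD}$ is an isomorphism on every derived fiber over $X^k$, and hence an isomorphism. \qed

\section{Slope stable sheaves}

We return to Assumption \ref{A1}.

\subsection{Proof of Theorem \ref{T1}}
We apply Theorem \ref{T4} to the pair $(v^\vee,w)$. The use of objects of minimal degree goes back to Yoshioka \cite{Y}. Let $u=v^\vee+w$. Its rank is $R=r+r'$, and $\langle u,u\rangle=2(d_v+d_w-k)>2m^2$. Write $(R,e'-e)=m(q,p)$, and set
$$\delta(y)=q\deg y-p\ \mathrm{rank}\,y.$$
Then $\delta(u)=0$, $\delta(w)=1$ and $\delta(v^\vee)=-1$. In particular $p$ and $q$ are coprime, and so are the rank and degree of each of $v$, $w$.

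Let $\beta=c_1(u)/R$, and let $\omega$ be the positive multiple of $H$ with $\omega^2=\langle u,u\rangle/R^2$. The central charge $Z=\langle e^{\beta+i\omega},\cdot\rangle$ has real part $\langle u,\cdot\rangle/R$, and its imaginary part is a positive multiple of $\delta$. So its image is discrete. Let $y=e^\beta(\varrho,D,\chi)$ be a $(-2)$-class with $\varrho>0$ and $\delta(y)=0$. Then $q$ divides $\varrho$, and $D^2\leq0$ gives $\chi\leq1/\varrho$. Since $q^2\omega^2>2$, we have
$$Z(y)=\varrho\,\omega^2/2-\chi>0.$$
By \cite[Sections 6 and 11]{Br}, $Z$ defines a stability condition $\sigma$ on the tilt of $\mathrm{Coh}\,X$ at the slope of $u$.

An object $F$ of class $w$ in this heart has $\delta=1$. So it is semistable if and only if it has no nonzero subobject with $\delta=0$, and it is then stable. In that case $\mathcal H^{-1}(F)=0$; otherwise $\mathcal H^0(F)$ would have $\delta=0$, and $F$ would have negative rank. Similarly, if $F$ had torsion, its torsion-free quotient would have $\delta=0$, which is impossible in the heart. If $F$ were not slope stable, a saturated destabilizing subsheaf and its quotient would both have $\delta\geq1$. Conversely, a slope stable sheaf receives no nonzero map from an object of the heart with $\delta=0$.

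Thus the $\sigma$-stable objects of class $w$ are the sheaves in $M_w$, with phase in $(0,1)$. We apply the same argument to $v$ and $-\beta$, and dualize. The $\sigma$-stable objects of class $v^\vee$ are then the $A^\vee$ with $A\in M_v$, with phase in $(-1,0)$. Neither class has strictly semistable objects. Since $Z(u)>0$, the two phases differ by less than one.

If $Z(y)\in\Pi$, then $-1<\delta(y)<1$, so $\delta(y)=0$. Hence $y=tu+y_0$, with $0<t<1$ and $y_0\in\ker Z$. This kernel is negative definite and orthogonal to $u$. Therefore
$$\langle y,u-y\rangle=t(1-t)\langle u,u\rangle-\langle y_0,y_0\rangle>0.$$
The vectors $v^\vee$, $w$ and the point class are independent because $m\neq0$. The rest of Assumption \ref{A2}(iv) follows from the next Lemma, applied to a single box on $M_v$ and on $M_w$. \qed

\begin{lemma}\label{schur}
If the points $x_i$ are distinct and each $\lambda_i$ has at most $r$ rows, then the derived Schur functor product $\bigotimes_i\mathbb S_{\lambda_i}A_{x_i}$ is a sheaf on $\mathcal M_v$. Hence it agrees with the underived product.
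\end{lemma}

\begin{proof}
For $A\in M_v$, let $l_i$ be the length of $A^{\vee\vee}/A$ at $x_i$, and let $l=\sum l_i$. Replacing $A$ by $A^{\vee\vee}$ near the $x_i$ gives a slope stable sheaf, whose moduli space has dimension $\dim M_v-2rl$. The punctual Quot scheme of length $l_i>0$ has dimension $rl_i-1$ by \cite{EL}. So the locus with given $l>0$ has codimension at least $rl+1$.

Near a point of this locus, $A_{x_i}$ is represented by a complex $\O^{j_i}\to\O^{r+j_i}$, where
$$j_i=\dim\mathrm{Tor}_2(A^{\vee\vee}/A,\O_{x_i})\leq l_i.$$
Its Schur complex has the terms $\mathbb S_{\lambda_i/\nu}(\O^{r+j_i})\otimes\mathbb S_{\nu^T}(\O^{j_i})$ in degree $-|\nu|$. Such a term vanishes unless $\nu$ has at most $r$ rows and $j_i$ columns. The product is thus locally a free complex of length at most $rl$. Consequently, at every scheme-theoretic point it is represented by a free complex of length at most the depth. The acyclicity lemma \cite{PS}, applied at a generic point of the support of the negative cohomology, shows that this support is empty.
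\end{proof}

\subsection{Proof of Theorem \ref{T2}}
Restrict Theorem \ref{T1} to the point of $X^k$ in which $x_i$ is repeated $|\lambda_i|$ times, and decompose under the group $\prod_i\mathfrak S_{|\lambda_i|}$. Tensoring with the sign character transposes Young diagrams. We obtain
$$H^{-j}\Big(M_w,\Theta_v\otimes\bigotimes_i\mathbb S_{\lambda_i^T}F_{x_i}\Big)^\vee\cong H^j\Big(M_v,\Theta_w\otimes\bigotimes_i\mathbb S_{\lambda_i}A_{x_i}\Big)$$
for all $j$. By Lemma \ref{schur}, both coefficient complexes are sheaves. The left side vanishes for $j>0$, and the right side for $j<0$. So both vanish for $j\neq0$. Local freeness over the configuration space follows by base change. \qed

\section{The Verlinde numbers}

{\it Proof of Theorem \ref{T3}.} By Theorem \ref{T2}, it suffices to compute the Euler characteristic. For classes $P_1,\ldots,P_k\in K(X)$, consider
$$I=\chi\Big(M_v,\ \Theta_w\otimes\bigotimes_i\R\Gamma(X,A\otimes P_i)\Big).$$
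By Riemann-Roch, this is a descendent integral. Oberdieck's universality theorem \cite[Section 2]{Ob}, which rests on Markman's work, states that for $d_v\geq1$ such an integral depends only on the Mukai pairings among the classes involved. It does not otherwise depend on the surface. Here the pairings are $d_v$, $d_w$, $k$ and
$$\chi(v\otimes P_i),\qquad\chi(w,P_i),\qquad\chi(P_i,P_{i'}).$$
For $P_i=\O_{x_i}$, the last three are $r$, $r'$ and $0$.

We realize the same numbers on a Hilbert scheme. Choose an elliptic $K3$ surface $Y$ with a line bundle $L$ of square $2d_w$ and fiber degree $-r'$. Take $M_v=Y^{[n]}$ with $n=d_v+1$, take $w=(0,L,k)$, and let the $P_i$ be line bundles of degree $r$ on distinct smooth fibers. Then $\Theta_w=L_{(n)}$ is pulled back from the symmetric power, and
$$\R\Gamma(Y,A\otimes P_i)=r-P_i^{[n]}\ \text{ in $K$-theory},\qquad\chi(L\otimes P_i)=r-r',\qquad\chi(L)=d_w+2.$$

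The Hilbert-Chow pushforward of $P^{[n]}$ is the sheaf of $\mathfrak S_n$-invariants of $\bigoplus_l\mathrm{pr}_l^\star P$, see \cite{Sc}. Locally, the Hilbert-Chow morphism is a product over the points of the support of a cycle. Since the $P_i$ have disjoint supports, the pushforward of $P_1^{[n]}\otimes\cdots\otimes P_j^{[n]}$ is therefore the sheaf of invariants of $\bigotimes_{i\leq j}\bigoplus_l\mathrm{pr}_l^\star P_i$. In this product, only the terms in which the $P_i$ occupy distinct factors of $Y^n$ survive. Hence
$$\R\Gamma\big(L_{(n)}\otimes P_1^{[n]}\otimes\cdots\otimes P_j^{[n]}\big)=\bigotimes_{i\leq j}\R\Gamma(L\otimes P_i)\otimes\mathrm{Sym}^{n-j}\,\R\Gamma(L).$$
Writing $N=d_v+d_w+2$, we find
\begin{align*}
I&=\sum_{j=0}^k\binom kj\,r^{k-j}(r'-r)^j\binom{N-j}{n-j}\\
&=[z^n]\ (1+z)^{N-k}\big(r(1+z)+(r'-r)z\big)^k=[z^n]\ (1+z)^{N-k}(r+r'z)^k.
\end{align*}
This is the formula of the Theorem. \qed

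\end{document}
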